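\documentclass[12pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spe}{sp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\dec}{\mathrm{dec}}
\newcommand{\Mas}{\mathrm{Mas}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\eps}{\epsilon}
\newcommand{\gam}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\sig}{\sigma}
\newcommand{\Lam}{\Lambda}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbT}{\mathbb{T}}
\newcommand{\dbU}{\mathbb{U}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
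\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}

\begin{document}

\title{Galois groups and trilogarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of a prime $p$, and let $G_F$ be the absolute Galois group of a field $F$ with a primitive $q$th root of unity.
We show that the fourth term of the mod-$q$ Zassenhaus filtration of $G_F$ is the intersection of the kernels of the unipotent representations $G_F\to\dbU_4(\dbZ/q)$.
This carries the intersection theorem of Efrat and Min\'a\v c one step further down the filtration, and proves the kernel $4$-unipotent conjecture for all fields and all primes, including $2$.
For $q=2$ the fixed field of this subgroup is generated by the radicals $\sqrt{1+\sqrt y+\sqrt{1+y}}$, $y\in F$.
The main step is to show that, modulo $q$, the linear relations between Steinberg elements are generated by the symbols of trilogarithms.
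\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$ and a power $q>1$ of $p$.
Let $F$ be a field with a primitive $q$th root of unity, and let $G_F$ be its absolute Galois group.
For a profinite group $G$ we write $H^*(G)=H^*(G,\dbZ/q)$, and we denote its lower central series by $\gam_n(G)$.
For $n=2,3,4$ put
\[
G_{(n)}=G^{\del_nq}\,\gam_2(G)^q\,\gam_n(G),
\qquad
\del_n=\begin{cases}p& p<n,\\ 1& p\geq n.\end{cases}
\]
When $q=p$ these are terms of the Zassenhaus filtration.
Let $\dbU_n(\dbZ/q)$ be the group of unipotent upper-triangular $n\times n$ matrices over $\dbZ/q$.

Efrat and Min\'a\v c \cite[Th.\ A]{EM17} proved that $G_F/(G_F)_{(3)}$ is the smallest quotient of $G_F$ which determines $H^*(G_F)$.
For $q=p$ odd they also proved that the fixed field of $(G_F)_{(3)}$ is a compositum of cyclic and Heisenberg extensions \cite[Th.\ D]{EM17}; see \cite{MSp96} for $q=2$.
As Efrat \cite{Efr14} observed, this says that $(G_F)_{(3)}$ is cut out by the representations in $\dbU_3(\dbF_p)$.
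We prove the corresponding statement for the next term, with no restriction on $q$.

\begin{thmA}
For $n=3,4$ one has
\[
(G_F)_{(n)}=\bigcap\{\Ker(\rho)\ |\ \rho\colon G_F\to\dbU_n(\dbZ/q)\}.
\]
\end{thmA}

The case $n=3$ follows from the Merkurjev--Suslin theorem, as in \cite{EM17}.
The case $n=4$, $q=p$ is the kernel $4$-unipotent conjecture of Min\'a\v c and T\^an \cite[Conj.\ 8.3]{MT17}.
The property was known for free pro-$p$ groups \cite{Efr14}, for odd rigid fields \cite{MT15}, and for Demu\v skin groups (see the introduction of \cite{MTT25}).
It fails for general pro-$p$ groups \cite[Appendix]{MT15}.

Theorem A is proved in \S\ref{section intersection}, in a stronger form which uses only one-parameter families of representations.
This makes the fixed field $F_{(4)}$ of $(G_F)_{(4)}$ explicit.
For $p$ odd and $\sig$ of order $p$, let $B_{p^4}=\dbF_p[\sig]/(\sig-1)^3\rtimes\langle\sig\rangle$.

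\begin{thmB}
Suppose that $q=p$.
\begin{enumerate}
\item[(a)]
If $p=2$, then $F_{(4)}$ is generated over $F$ by the elements
\[
\sqrt{1+\sqrt y+\sqrt{1+y}},\qquad y\in F\setminus\{0,-1\},
\]
with all choices of the square roots.
\item[(b)]
If $p>2$, then $F_{(4)}$ is the compositum of the Galois extensions of $F$ whose group embeds in $B_{p^4}$.
\item[(c)]
$F_{(4)}$ is a compositum of Galois extensions of $F$ of degree at most $64$ if $p=2$, and at most $p^4$ if $p>2$.
Neither bound can be lowered.
\end{enumerate}
\end{thmB}

The quotient $G_F/(G_F)_{(4)}$ has a minimality property parallel to that of $G_F/(G_F)_{(3)}$.
Let $H^*(G)_\Mas$ be the subring of $H^*(G)$ generated by $H^1(G)$ and by all values of triple Massey products of elements of $H^1(G)$.
In \S\ref{section Massey} we deduce:

\begin{thmC}
For a closed normal subgroup $N$ of $G_F$, one has $N\leq(G_F)_{(4)}$ if and only if inflation maps $H^*(G_F/N)_\Mas$ isomorphically onto $H^*(G_F)$.
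\end{thmC}

Next consider the descending $q$-central sequence, given by $G^{(1)}=G$ and $G^{(n+1)}=(G^{(n)})^q[G^{(n)},G]$.
For $q=p$, the subgroup $G_F^{(3)}$ was described in \cite{EM11} as an intersection of subgroups of bounded index.
In \S\ref{section central} we do this for $G_F^{(4)}$.
Let $\dbT$ be the group of upper-triangular $3\times3$ matrices over $\dbZ/q^4$ which are congruent to $1$ modulo $q$.

\begin{thmD}
$G_F^{(4)}$ is the intersection of the kernels of all homomorphisms from $G_F$ to $\dbU_4(\dbZ/q)$ or to $\dbT$.
\end{thmD}

All of this rests on a result about Milnor $K$-theory.
Let $V(F)=F^\times/(F^\times)^q$, written additively, and let $(x)$ be the class of $x\in F^\times$.
Let $E^*(F)$ be the tensor algebra of $V(F)$ over $\dbZ/q$ modulo the relations $(x)(-x)=0$.
For $x\neq0,1$ put $[x]=(x)(1-x)\in E^2(F)$, and let $J(F)$ be the span of these \textsl{Steinberg elements}.

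\begin{thmE}
The kernel of the multiplication map $J(F)\otimes V(F)\to E^3(F)$ is generated by the elements $[x]\otimes(-x)$, $x\in F\setminus\{0,1\}$.
\end{thmE}

Up to signs, $[x]\otimes(-x)$ is the symbol of the trilogarithm at $x$.
Thus Theorem E says that a mod-$q$ form of Goncharov's weight $3$ complex \cite{Gon95} is exact in the middle.
The representations we use are mod-$q$ versions of the Galois trilogarithm; compare \cite{NW02}, \cite{Wic12}.
For the relation of Goncharov's complex to $K$-theory with rational coefficients see \cite{Bol24} and \cite{KRS26}.

The proof of Theorem E occupies the last two sections, which depend only on \S\ref{section preliminaries}.
In \S\ref{section simplices} we write every element of the kernel as the difference of two specializations of an element of the kernel over $F(t)$.
This uses the Rost--Voevodsky theorem and the semi-local simplices of Suslin and Voevodsky \cite{SV00}.
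In \S\ref{section function fields} we show that over $F(t)$ every element of the kernel is constant modulo symbols of trilogarithms.
With rational coefficients, a homotopy invariance theorem of this kind is due to Rudenko \cite{Rud21}.
We follow him in using the degree filtration of Milnor and Tate, Suslin's theorem on the Bloch group, and the group ring of the multiplicative group of a residue field.
His results hold modulo torsion, whereas here no torsion may be lost.
The delicate point is an obstruction of exponent $2$, which is removed in Lemma \ref{quadratic}.

Our arguments stop at $n=4$.
We do not decide whether all the later terms of the two filtrations are intersections of open subgroups of bounded index.

\section{Preliminaries}
\label{section preliminaries}
We put $\Lam=\dbZ/q$, and tensor products of $\Lam$-modules are taken over $\Lam$.
Subgroups of profinite groups are closed and homomorphisms are continuous.
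Commutators are $[g,h]=g^{-1}h^{-1}gh$, and $e_{ij}$ are the matrix units.
The \textbf{superdiagonal} of a homomorphism $\rho\colon G\to\dbU_{n+1}(\Lam)$ is the sequence $(\rho_{12},\ldots,\rho_{n,n+1})$ in $H^1(G)$.

\subsection*{A) Free pro-$p$ groups}
Let $S$ be a free pro-$p$ group with basis $(s_i)$, and let $(\chi_i)$ be the dual basis of $V=H^1(S)$.
The Magnus homomorphism $s_i\mapsto1+X_i$ attaches to $s\in S$ a noncommutative power series over $\Lam$.
Let $\langle s,\chi_{i_1}\otimes\cdots\otimes\chi_{i_n}\rangle$ be the coefficient of $X_{i_1}\cdots X_{i_n}$ in this series, and define $\langle s,T\rangle$ for $T\in V^{\otimes n}$ by linearity.
For $a,b\in V$ we have
\begin{equation}
\label{product}
\langle ss',a\otimes b\rangle=\langle s,a\otimes b\rangle+\langle s',a\otimes b\rangle+a(s)b(s').
\end{equation}

\begin{lem}
\label{Magnus}
\begin{enumerate}
\item[(a)]
For $n=2,3,4$, the subgroup $S_{(n)}$ consists of the elements whose Magnus series is $1$ modulo terms of degree $\geq n$.
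\item[(b)]
For $n=2,3$, the group $S_{(n)}/S_{(n+1)}$ is central in $S/S_{(n+1)}$ and is killed by $q$.
Every homomorphism from it to $\Lam$ has the form $\langle\cdot,T\rangle$ with $T\in V^{\otimes n}$.
\item[(c)]
Let $n=2,3$, and let $\rho\colon S\to\dbU_{n+1}(\Lam)$ have superdiagonal $(a_1,\ldots,a_n)$.
For $s\in S_{(n)}$ one has
\[
\rho(s)=1+\langle s,a_1\otimes\cdots\otimes a_n\rangle e_{1,n+1}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(a)\quad
By a limit argument we may assume that $S$ has finite rank.
Let $D_n$ be the subgroup defined by the stated condition.
It contains $\gam_n(S)$ and $\gam_2(S)^q$.
It contains $S^{\del_nq}$ because $q$ divides $\binom{\del_nq}k$ for $1\leq k<n$.

Conversely, let $s\in D_n$ and write $s\equiv\prod s_i^{m_i}\pmod{\gam_2(S)}$.
Then $(1+X)^{m_i}\equiv1\pmod{X^n}$.
The coefficient of $X$, together with that of $X^p$ if $p<n$, shows that $\del_nq$ divides $m_i$.
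So we may assume that $s\in\gam_2(S)$.
By the theorem of Magnus and Witt, $\gam_k(S)/\gam_{k+1}(S)$ is the degree $k$ part of the free Lie algebra over $\dbZ_p$, and this is a direct summand of the degree $k$ part of the free associative algebra.
Hence $\gam_k(S)\cap D_n\leq\gam_k(S)^q\gam_{k+1}(S)$ for $2\leq k<n$, and $s\in S_{(n)}$.

(b)\quad
By (a), the degree $n$ part of the Magnus series gives an injective, conjugation invariant homomorphism on $S_{(n)}/S_{(n+1)}$.
Thus the characters $\langle\cdot,T\rangle$ separate points, and by Pontrjagin duality there are no others.

(c)\quad
Substitute $\rho(s_i)-1$ for $X_i$.
\end{proof}

In particular, for $n=3,4$ and any profinite group $G$, every homomorphism $G\to\dbU_n(\Lam)$ is trivial on $G_{(n)}$, and $G^{(n)}\leq G_{(n)}$.

\subsection*{B) Skew-commutative algebras}
Let $U$ be a free $\Lam$-module with a given element $\eps$ such that $2\eps=0$.
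Let $\Sigma(U)\subseteq U\otimes U$ be the span of the tensors $u\otimes(u+\eps)$.
It contains the span $\Sigma_0(U)$ of the tensors $u\otimes v+v\otimes u$.
Let $E^*(U)$ be the tensor algebra of $U$ modulo the ideal generated by $\Sigma(U)$.

The algebra $E^*(U\oplus\Lam v)$ is obtained from $E^*(U)$ by adjoining an element $v$ which anticommutes with $U$ and satisfies $v^2=\eps v$.
Therefore, as in \cite[\S2]{Mil70},
\begin{equation}
\label{adjoin}
E^n(U\oplus\Lam v)=E^n(U)\oplus E^{n-1}(U)v.
\end{equation}
So $E^*(U)$ embeds in $E^*(U')$ whenever $U\subseteq U'$ and $U'/U$ is free.

\begin{lem}
\label{linear algebra}
\begin{enumerate}
\item[(a)]
Let $W\subseteq U$ be a submodule with $U/W$ free.
The kernel of $W\otimes U\to E^2(U)$ is spanned by the tensors $w\otimes(w+\eps)$, $w\in W$.
\item[(b)]
If $T\in\Sigma(U)\otimes U$ has trivial image in $\Sym^3(U/2U)$, then $T\in\Sigma_0(U)\otimes U$.
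\end{enumerate}
\end{lem}
\begin{proof}
(a)\quad
We can write $U=W\oplus C$ with $\eps\in W$ or $\eps\in C$.
Indeed, if $\eps\notin W$, then $\eps=(q/2)z$, where the image of $z$ in $U/W$ has order $q$.
This image is part of a basis, so we may choose $C$ to contain $z$.

Modulo the stated span, an element $T$ of the kernel has the form
\[
T=\sum_kc_k\otimes(c_k+\eps)+\sum_j(w_j\otimes c'_j+c'_j\otimes w_j),
\]
with $c_k,c'_j\in C$ and $w_j\in W$.
Its components in $C\otimes C$ and $C\otimes W$ vanish.
If $\eps\in C$, the first sum is the $C\otimes C$ component, so it is zero.
If $\eps\in W$, then $\sum c_k\otimes c_k=0$.
Hence $\sum c_k$ has square zero in $\Sym(C/2C)$, so it lies in $2C$, and again the first sum is zero.
The $C\otimes W$ component now gives $\sum c'_j\otimes w_j=0$, whence $T=0$.

(b)\quad
Modulo $\Sigma_0(U)$, the map $u\mapsto u\otimes(u+\eps)$ is additive and kills $2U$ and $\eps$.
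So we may assume that $p=2$.
Take a basis $(\chi_i)$ of $U$ and write $T\equiv\sum u_i\otimes(u_i+\eps)\otimes\chi_i$ modulo $\Sigma_0(U)\otimes U$.
In the polynomial ring $\Sym(U/2U)=\dbF_2[\chi_i]$ we have
\[
\sum u_i(u_i+\eps)\chi_i=0.
\]
If $\eps\in2U$, then applying $\partial/\partial\chi_i$ gives $u_i\in2U$, as required.
Otherwise $q=2$, and we may assume that $\eps=\chi_0$ and that no $u_i$ involves $\chi_0$.
Setting $\chi_0=0$ we get as before $u_i=0$ for $i\neq0$.
The equation then gives $u_0=0$.
\end{proof}

\subsection*{C) Galois cohomology}
From now on $F$ contains a fixed primitive $q$th root of unity $\zeta$.
For an integral domain $\calO$ containing $F$, let $V(\calO)=\calO^\times/(\calO^\times)^q$.
If $x^p=y^q$, then $x=(\zeta^iy)^{q/p}$ for some $i$.
Thus the elements of $V(\calO)$ killed by $p$ are divisible by $q/p$, so $V(\calO)$ is a free $\Lam$-module.
We put $E^*(\calO)=E^*(V(\calO))$ with $\eps=(-1)$, and
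\[
\calO^\flat=\{x\in\calO\ |\ x,1-x\in\calO^\times\}.
\]
Note that $E^2(F)/J(F)=K_2(F)/q$.

Kummer theory identifies $V(F)$ with $H^1(G_F)$.
By the theorem of Rost and Voevodsky \cite{Voe11}, this extends to an isomorphism $K^M_*(F)/q\cong H^*(G_F)$.
In degree $2$ this is due to Merkurjev and Suslin \cite{MSu82}, and says that the kernel of the cup product on $V(F)^{\otimes2}$ is spanned by the tensors $(x)\otimes(1-x)$.

For $q=p$ the next proposition is the vanishing of triple Massey products, proved in \cite{Mat14}, \cite{EMa17} and \cite{MT16}.
The argument with Hilbert's Theorem 90 which is used there adapts to every $q$.

\begin{prop}
\label{triple}
Let $a,b,c\in F^\times$ satisfy $(a)\cup(b)=(b)\cup(c)=0$.
Then some homomorphism $G_F\to\dbU_4(\Lam)$ has superdiagonal $((a),(b),(c))$.
\end{prop}
\begin{proof}
The algebras $F_a=F[X]/(X^q-a)$ and $F_c=F[X]/(X^q-c)$ are Galois over $F$, with cyclic groups $\langle\sig\rangle$ and $\langle\tau\rangle$ of order $q$.
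By assumption $b$ is the norm of some $u\in F_a^\times$ and of some $v\in F_c^\times$.
Hilbert's Theorem 90 for the action of $\sig\tau$ on $F_a\otimes F_c$ gives a unit $e$ with $u/v=\sig\tau(e)/e$.
Its norm $y\in F_a^\times$ satisfies $\sig(y)/y=u^q/b$, and $(y)\cup(c)=0$ over $F_a$.

Put $N=\sum_{i=0}^{q-1}\sig^i$ and $D=\sum_{i=0}^{q-1}i\sig^i$.
As $(\sig-1)D=q-N$, we have $y=f\cdot u^D$ with $f\in F^\times$.

Shapiro's lemma identifies $H^*(F_a,\Lam)$ with $H^*(G_F,\Lam[\sig])$, compatibly with the action of $\sig$.
We may choose the generator $\sig$ so that $g\in G_F$ acts on $\Lam[\sig]$ as $\sig^{-(a)(g)}$.
The submodule $M=D\Lam[\sig]$ has basis $N,D$, with $gN=N$ and $gD=D+(a)(g)N$.
Let $\beta\in H^1(G_F,M)$ be the sum of the image of $(u)$ under $D\colon\Lam[\sig]\to M$ and the image of $(f)$ under $\Lam\cong\Lam N\subseteq M$.
Then $\beta$ maps to $(b)$ in $H^1(G_F,M/\Lam N)$ and to $(y)$ in $H^1(G_F,\Lam[\sig])$.

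Since $(b)\cup(c)=0$, the class $\beta\cup(c)$ is the image of some $\theta\in H^2(G_F,\Lam N)$.
The restriction of $\theta$ to $F_a$ is $(y)\cup(c)=0$.
A Brauer class split by $F_a$ is cyclic, so $\theta\in(a)\cup H^1(G_F)$.
This is the image of the connecting map $H^1(G_F,M/\Lam N)\to H^2(G_F,\Lam N)$.
Hence $\beta\cup(c)=0$.

Represent $\beta$ by a cocycle $z=z_1N+(b)D$, and take a cochain $m=m_1N+m_2D$ with $m(gh)=m(g)+gm(h)+(c)(h)z(g)$.
The required homomorphism is
\[
\begin{pmatrix}1&(a)&z_1&m_1\\0&1&(b)&m_2\\0&0&1&(c)\\0&0&0&1\end{pmatrix}.
\qedhere
\]
\end{proof}

\section{Duality}
\label{section duality}
In this section we use Theorem E to find generators for the character groups of $G_{(2)}/G_{(3)}$ and $G_{(3)}/G_{(4)}$, where $G=G_F$.
Characters take values in $\Lam$.

Since $G/G_{(4)}$ is a pro-$p$ group, we may work with the maximal pro-$p$ quotient $G(p)$.
Take a minimal presentation
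\[
1\to R\to S\xrightarrow{\pi}G(p)\to1
\]
with $S$ free pro-$p$.
The inflation $V(F)\to H^1(S)$ is an injection of free $\Lam$-modules which is bijective on the $p$-torsion, so it is an isomorphism.
We denote both modules by $V$.
It follows that $R\leq S_{(2)}$.

Let $n=2,3$.
By Lemma \ref{Magnus}(b), every character $\psi$ of $G_{(n)}/G_{(n+1)}$ is \textbf{represented} by some $T\in V^{\otimes n}$, in the sense that $\psi(\pi(s))=\langle s,T\rangle$ for $s\in S_{(n)}$.
By Lemma \ref{Magnus}(c), the corner entry of a homomorphism $\rho\colon G\to\dbU_{n+1}(\Lam)$ restricts to such a character $\psi_\rho$.
It is represented by the tensor product of the superdiagonal entries of $\rho$.

\begin{defin}
A \textbf{Steinberg family in $\dbU_3$} is a set of homomorphisms $G\to\dbU_3(\Lam)$ which contains, for every $x\in F^\flat$, one with superdiagonal $((x),(1-x))$.

A \textbf{Steinberg family in $\dbU_4$} is a set of homomorphisms $G\to\dbU_4(\Lam)$ which contains, for every $x\in F^\flat$, one with superdiagonal $((-x),(x),(1-x))$ and, if $p=3$, also one with superdiagonal $((x),(x),(x))$.
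\end{defin}

\begin{lem}
\label{degree two}
If $T\in V^{\otimes2}$ and $\langle R,T\rangle=0$, then $T$ is a linear combination of tensors $(x)\otimes(1-x)$.
\end{lem}
\begin{proof}
By \eqref{product}, the function $\langle\cdot,T\rangle$ descends to $G(p)$, and its coboundary represents the image of $-T$ under the cup product.
Now apply the Merkurjev--Suslin theorem.
\end{proof}

\begin{prop}
\label{characters}
Let $n=2,3$, and let $\calF$ be a Steinberg family in $\dbU_{n+1}$.
The characters $\psi_\rho$, $\rho\in\calF$, generate the character group of $G_{(n)}/G_{(n+1)}$.
\end{prop}
\begin{proof}
For $n=2$ this follows from Lemma \ref{degree two}.
Let $n=3$, and define an endomorphism $\partial$ of $V^{\otimes3}$ by
\[
\partial(a\otimes b\otimes c)=a\otimes b\otimes c-b\otimes c\otimes a.
\]
Its image maps to zero in $E^3(F)$ and in $\Sym^3(V/2V)$.
For $r\in S_{(2)}$ and $s\in S$, the Magnus series of $[r,s]$ is $1+(r-1)(s-1)-(s-1)(r-1)$ up to terms of degree $\geq4$.
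So if $\partial T=\sum T_i\otimes\chi_i$, then
\begin{equation}
\label{commutator}
\langle[r,s],T\rangle=\sum_i\langle r,T_i\rangle\chi_i(s).
\end{equation}

Let $T$ represent a character $\psi$ of $G_{(3)}/G_{(4)}$.
Taking $r\in R$ and $s=s_i$ in \eqref{commutator}, we get $\langle R,T_i\rangle=0$.
By Lemma \ref{degree two}, the image of $\partial T$ in $E^2(F)\otimes V$ lies in $J(F)\otimes V$.
By Theorem E it is therefore a linear combination of elements $[x]\otimes(-x)$.
On the other hand, $\partial((-x)\otimes(x)\otimes(1-x))$ has image $-[x]\otimes(-x)$.
After changing $\psi$ by a linear combination of the $\psi_\rho$, we may thus assume that $\partial T\in\Sigma(V)\otimes V$.
By Lemma \ref{linear algebra}(b), all $T_i$ then lie in $\Sigma_0(V)$.

By \eqref{product}, the map $s\mapsto\langle s,a\otimes b+b\otimes a\rangle-a(s)b(s)$ is a homomorphism $S\to\Lam$.
Hence $\langle S_{(2)},\Sigma_0(V)\rangle=0$.
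Now \eqref{commutator} shows that $\langle\cdot,T\rangle$ vanishes on $[S_{(2)},S]=\gam_2(S)^q\gam_3(S)$.
If $p\neq3$, then $\del_3=\del_4$, so $S_{(3)}=S_{(4)}\gam_3(S)$ and $\psi=0$.

Let $p=3$.
Modulo $\gam_2(S)^q\gam_3(S)$, the map $s\mapsto s^q$ is a homomorphism from $S$ onto $S_{(3)}$.
So $\psi$ is determined by the element $\chi$ of $V$ given by $\chi(s)=\langle s^q,T\rangle$.
As $S^{3q}\leq S_{(4)}$, we have $3\chi=0$.
Since $\binom q3$ has order $3$ in $\Lam$ and $V$ is free, $\chi=\binom q3a$ for some $a\in V$.
Finally, $\partial(a^{\otimes3})=0$ and
\[
\langle s^q,a^{\otimes3}\rangle=\tbinom q3a(s)^3=\tbinom q3a(s).
\]
Hence $\psi$ is represented by $a^{\otimes3}$, so it is zero or one of the $\psi_\rho$.
\end{proof}

\section{$G_{(4)}$ as an intersection}
\label{section intersection}

\begin{thm}
\label{families}
Let $n=3,4$.
Steinberg families in $\dbU_n$ exist, and every such family $\calF$ satisfies $(G_F)_{(n)}=\bigcap_{\rho\in\calF}\Ker(\rho)$.
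\end{thm}
\begin{proof}
We have $(-x)\cup(x)=(x)\cup(1-x)=0$, and $(-x)=(x)$ for $p$ odd.
So Proposition \ref{triple} gives a Steinberg family in $\dbU_4$.
The lower right $3\times3$ blocks of any such family form a Steinberg family in $\dbU_3$.

We already know that $(G_F)_{(n)}$ lies in the intersection.
Conversely, let $g$ lie in the intersection.
Then every Kummer character vanishes at $g$, so $g\in(G_F)_{(2)}$.
Proposition \ref{characters} gives $g\in(G_F)_{(3)}$, and if $n=4$, a second application gives $g\in(G_F)_{(4)}$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Apply Theorem \ref{families} to the family of all homomorphisms $G_F\to\dbU_n(\Lam)$.
\end{proof}

When $q=p$, Steinberg families can be written down by Kummer theory.
Let $\chi\colon G_F\to\Gamma$ be a homomorphism to a finite group.
Let $\alpha_\gam$, $\gam\in\Gamma$, be nonzero elements of the separable closure of $F$ with $g\alpha_\gam=\alpha_{\chi(g)\gam}$.
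Choose $p$th roots $\eta_\gam$ of the $\alpha_\gam$, and define $c_\gam(g)\in\dbF_p$ by $g\eta_{\chi(g)^{-1}\gam}=\zeta^{c_\gam(g)}\eta_\gam$.
Then
\begin{equation}
\label{wreath}
G_F\to\dbF_p[\Gamma]\rtimes\Gamma,\qquad g\mapsto\Bigl(\sum_\gam c_\gam(g)\gam,\ \chi(g)\Bigr)
\end{equation}
is a homomorphism, and $\sum_\gam c_\gam$ is the Kummer character of $\prod_\gam\alpha_\gam\in F^\times$.

\begin{proof}[Proof of Theorem B]
(a)\quad
Let $\Gamma=\langle1+e_{12},1+e_{34}\rangle\cong(\dbZ/2)^2$.
Sending $1\in\dbF_2[\Gamma]$ to $1+e_{23}$ identifies $\dbF_2[\Gamma]\rtimes\Gamma$ with $\dbU_4(\dbF_2)$, and the augmentation with the $(2,3)$-entry.
For $x\in F^\flat$ take $\chi=((-x),(1-x))$, and let the $\alpha_\gam$ be the four elements $1\pm\sqrt{-x}\pm\sqrt{1-x}$.
Since
\[
(1\pm\sqrt{-x})^2-(1-x)=\pm2\sqrt{-x},
\]
their product is $4x$.
So \eqref{wreath} has superdiagonal $((-x),(x),(1-x))$.
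The fixed field of its kernel is generated by the $\eta_\gam$.
Now put $y=-x$ and apply Theorem \ref{families}.

\medskip

(b)\quad
Let $\sig=1+e_{12}+e_{23}$ and $\Gamma=\langle\sig\rangle\cong\dbZ/p$.
Sending $1\in\dbF_p[\Gamma]$ to $1+e_{34}$ gives a homomorphism $\dbF_p[\Gamma]\rtimes\Gamma\to\dbU_4(\dbF_p)$ with image isomorphic to $B_{p^4}$.
For $x\in F^\flat$ take $\chi(g)=\sig^{(x)(g)}$.
The elements $\alpha_{\sig^i}=1-\zeta^i\sqrt[p]x$ give the superdiagonal $((x),(x),(1-x))$.
For $p=3$ the elements $\alpha_{\sig^i}=\zeta^i\sqrt[3]x$ give the superdiagonal $((x),(x),(x))$.
Thus the homomorphisms $G_F\to B_{p^4}\leq\dbU_4(\dbF_p)$ form a Steinberg family.

\medskip

(c)\quad
The bounds follow from Theorem A and (b).
For $F=\mathbb C(t)$ the group $G_F$ is free of infinite rank, so $G_F/(G_F)_{(4)}$ has nilpotency class $3$.
Groups of order dividing $p^3$ have class at most $2$, so the bound $p^4$ is optimal.

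For $p=2$ take $F$ such that $G_F$ is the free profinite product of three groups of order $2$ \cite{HJ85}.
Then $\dbU_4(\dbF_2)$ is a quotient of $G_F/(G_F)_{(4)}$, so this group has class $3$.
It suffices to show that each quotient $H$ of it of class $3$ has order at least $64$.
Let $a,b,c$ be the images in $H$ of the three generators.
From $[a^2,b]=1$ we get $[[a,b],a]=[a,b]^{-2}=1$, and likewise for the other pairs.
So after relabelling $[[a,b],c]\neq1$.
By the Jacobi identity we may also assume that $[[b,c],a]\neq1$.
Hence $[a,b]$ and $[b,c]$ are linearly independent in $\gam_2(H)/\gam_3(H)$, and consequently $H/\gam_2(H)$ has rank $3$.
Thus $|H|\geq2^{3+2+1}$.
\end{proof}

\section{Quotients that determine Massey products}
\label{section Massey}
Let $\bar\dbU_4$ be the quotient of $\dbU_4(\Lam)$ by its center $1+\Lam e_{14}$.
The obstruction to lifting a homomorphism $\bar\rho\colon G\to\bar\dbU_4$ to $\dbU_4(\Lam)$ is the class $\omega(\bar\rho)\in H^2(G)$ of
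\[
\bar\rho_{12}\cup\bar\rho_{24}+\bar\rho_{13}\cup\bar\rho_{34}.
\]
By \cite{Dwy75}, these classes are, up to sign, the values of the triple Massey products of elements of $H^1(G)$.
If two homomorphisms have the same superdiagonal, then their $(1,3)$-entries and their $(2,4)$-entries differ by elements of $H^1(G)$.
So their obstructions agree modulo the subring $H^*(G)_\dec$ generated by $H^1(G)$.

\begin{proof}[Proof of Theorem C]
Write $G=G_F$.
By \cite[Th.\ A]{EM17}, inflation maps $H^*(G/N)_\dec$ isomorphically onto $H^*(G)$ exactly when $N\leq G_{(3)}$.

Let $N\leq G_{(4)}$ and $\bar\rho\colon G/N\to\bar\dbU_4$.
The cup products of consecutive superdiagonal entries of $\bar\rho$ vanish.
So Proposition \ref{triple} gives a homomorphism $G\to\dbU_4(\Lam)$ with the same superdiagonal, and this factors through $G/N$.
Hence $\omega(\bar\rho)$ is decomposable.
Thus $H^*(G/N)_\Mas=H^*(G/N)_\dec$, and this ring maps isomorphically onto $H^*(G)$.

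Conversely, suppose that $H^*(G/N)_\Mas\to H^*(G)$ is bijective.
As $H^*(G)$ is generated in degree $1$, its restriction to $H^*(G/N)_\dec$ is bijective as well, so $N\leq G_{(3)}$.
Let $\rho\colon G\to\dbU_4(\Lam)$.
By Lemma \ref{Magnus}(c) it induces $\bar\rho\colon G/N\to\bar\dbU_4$.
The class $\omega(\bar\rho)$ inflates to zero, so it is zero, and $\bar\rho$ lifts to $\rho'\colon G/N\to\dbU_4(\Lam)$.
The corner entries of $\rho$ and $\rho'$ differ by an element of $H^1(G)$, which vanishes on $N$.
Hence $N\leq\Ker(\rho)$, and Theorem A gives $N\leq G_{(4)}$.
\end{proof}

\section{The descending $q$-central sequence}
\label{section central}

\begin{lem}
\label{powers}
Let $G$ be a profinite group and $n=3,4$.
Every element of $G_{(n)}$ is congruent modulo $G^{(n)}$ to $h^q$ for some $h\in G^{\del_n}\gam_2(G)$.
\end{lem}
\begin{proof}
We may assume that $G^{(n)}=1$.
Write $\del=\del_n$, $\gam_i=\gam_i(G)$ and $H=G^\del\gam_2$.
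Then $\gam_n=1$, $\gam_3^q=1$, and $\gam_2$ is abelian.
The group $G_{(n)}$ is generated by $q$th powers of elements of $H$, and the set of all these powers is closed.
So it suffices to show that this set is stable under products.

We have $[H,\gam_2]\leq\gam_3^\del$.
Further, $[a^\del,b]$ is central modulo $\gam_2^\del$ for $a,b\in G$, so $[a^\del,b^\del]\in\gam_2^\del$.
Thus $\gam_2(H)\leq\gam_2^\del$ and $\gam_3(H)\leq\gam_3^\del$.
For $h,k\in H$ the Hall--Petrescu formula reads
\[
h^qk^q=(hk)^qc_2^{\binom q2}c_3^{\binom q3},\qquad c_i\in\gam_i(\langle h,k\rangle).
\]
Since $q$ divides $\del\binom qi$ for $1\leq i<n$, we get $h^qk^q=(hk)^qc^q$ with $c\in\gam_2$.
Apply the formula again to $hk$ and $c$.
This time $c_2\in\gam_3^\del$ and $c_3=1$, so $(hk)^qc^q=(hkc)^q$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Write $G=G_F$.
The elements of $\dbT^{(n)}$ are congruent to $1$ modulo $q^n$.
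So $G^{(4)}$ lies in the intersection.

Let $\theta\colon G\to(\dbZ/q^4)^\times$ be the cyclotomic character; thus $\theta\equiv1\pmod q$.
For $x\in F^\times$ let $\kappa_x\colon G\to\dbZ/q^4(1)$ be a Kummer cocycle which reduces to $(x)$ modulo $q$.
For $x\in F^\flat$ the cocycle $\kappa_x\cup\kappa_{1-x}$ is a coboundary, by the Steinberg relation.
Hence there is a function $f_x$ such that
\[
\begin{pmatrix}\theta^2&\theta\kappa_x&f_x\\0&\theta&\kappa_{1-x}\\0&0&1\end{pmatrix}
\]
is a homomorphism.
Modulo $q$ these homomorphisms form a Steinberg family in $\dbU_3$.
Multiplying the $(i,j)$-entry by $q^{j-i}$ gives a homomorphism $\lambda_x\colon G\to\dbT$.
Let $N_n$ be the group of all $g\in G$ such that $\lambda_x(g)\equiv1\pmod{q^n}$ for every $x$.
Then $N_2\leq G_{(2)}$, and $N_3\leq G_{(3)}$ by Theorem \ref{families}.

We show by induction that $N_n\cap G_{(n)}\leq G^{(n)}$ for $n=2,3,4$.
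For $n=2$ this is clear.
Let $n=3,4$ and $g\in N_n\cap G_{(n)}$, and take $h$ as in Lemma \ref{powers}.
Then $\lambda_x(h)^q\equiv1\pmod{q^n}$.
The matrix $\lambda_x(h)$ is congruent to $1$ modulo $p$.
If $p=2$ it is congruent to $1$ modulo $4$, since then $h\in G^2\gam_2(G)$.
Any matrix $A$ over $\dbZ_p$ with these congruences satisfies $v_p(A^p-1)=v_p(A-1)+1$.
Therefore $h\in N_{n-1}\leq G_{(n-1)}$.
By induction $h\in G^{(n-1)}$, so $g\in G^{(n)}$.

The case $n=4$ and Theorem A complete the proof.
\end{proof}

\section{Semi-local simplices}
\label{section simplices}
We now turn to Theorem E.
In this section $F$ is infinite and perfect, and $K=F(t)$.

Let $\calO_m$ be the semi-local ring of the algebraic simplex $t_0+\cdots+t_m=1$ over $F$ at its vertices.
These form a simplicial ring $\calO_\bullet$.
Here $\calO_0=F$, the ring $\calO_1\subseteq K$ consists of the functions which are regular at $0$ and $1$, and the two face maps $\calO_1\to F$ are the evaluations at these points.
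We use the following known facts.
\begin{enumerate}
\item[(i)]
For $n\geq1$, the total complex of $m\mapsto R\Gamma(\calO_m,\dbZ(n))$ is acyclic, where $\dbZ(n)$ is the motivic complex.
Indeed, by Levine's theorem (\cite{Lev08}, \cite[Th.\ 2.2.6]{KL10}) it computes the value at $F$ of the zeroth slice of $\dbZ(n)$, and this slice is zero.
\item[(ii)]
$\dbZ/q(n)$ is the truncation $\tau_{\leq n}$ of the derived image of $\mu_q^{\otimes n}$ from the \'etale to the Zariski site \cite{SV00}, \cite{Voe11}.
\item[(iii)]
Let $\calH^n$ be the Zariski sheaf associated with $H^n_\et(\cdot,\Lam)$.
Then $R\Gamma(\calO_m,\calH^n)$ is the group $H^n_\et(\calO_m,\Lam)$ placed in degree $0$ \cite{CHK97}.
\item[(iv)]
The relation $\{x,-x\}=0$ holds in the Milnor ring of $\calO_m$, and the norm residue map $K^M_n(\calO_m)/q\to H^n_\et(\calO_m,\Lam)$ is bijective \cite[\S2, \S7]{Ker09}.
\end{enumerate}

\begin{lem}
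\label{acyclic}
For $n\geq2$, all homotopy groups of $K^M_n(\calO_\bullet)/q$ vanish.
\end{lem}
\begin{proof}
Since $\zeta\in F$, (ii) gives an exact triangle
\[
\dbZ/q(n-1)\to\dbZ/q(n)\to\calH^n[-n]\to\dbZ/q(n-1)[1].
\]
Now apply (i) to the first two terms, and (iii) and (iv) to the third.
\end{proof}

Write $\{x\}$ for the basis elements of the free module $\Lam[\calO^\flat]$.
Put $A^2(\calO)=\Lam[\calO^\flat]$ and $A^3(\calO)=\Lam[\calO^\flat]\otimes V(\calO)$.
The rule $\{x\}\mapsto(x)(1-x)$ gives maps $A^n(\calO)\to E^n(\calO)$, $n=2,3$.
Let $N^n(\calO)$ be their kernels.

\begin{prop}
\label{deformation}
Let $n=2,3$ and $\alpha\in N^n(F)$.
If $n=2$, assume that the coefficients of $\alpha$ add up to zero.
Then $\alpha=\tilde\alpha(1)-\tilde\alpha(0)$ for some $\tilde\alpha\in N^n(\calO_1)$.
\end{prop}
\begin{proof}
We evaluate all functors at $\calO_\bullet$.
Every $a\in F^\times$ is joined to $1$ by the unit $1-t+ta$ of $\calO_1$, so $\pi_0V=0$.
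The chain complex of $V$ consists of free modules, and is therefore homotopy equivalent to a complex in degrees $\geq1$.
By the Eilenberg--Zilber theorem, $\pi_1(V^{\otimes n})=0$.
Over $F$, the kernel of $V^{\otimes n}\to E^n$ is spanned by pure tensors containing a factor $(a)\otimes(-a)$, and these are joined to $0$ in the same way.
So this kernel has trivial $\pi_0$, and $\pi_1E^n=0$.

By (iv), the cokernel of $A^n\to E^n$ is $K^M_n/q$.
Lemma \ref{acyclic} now shows that the image of $A^n\to E^n$ has trivial $\pi_1$.
Hence $\pi_0N^n\to\pi_0A^n$ is injective.

It remains to see that $\alpha$ is trivial in $\pi_0A^n$.
The element $\{x\}\otimes(1-t+ta)$ joins $\{x\}\otimes(a)$ to $0$, so $\pi_0A^3=0$.
For $n=2$, note that any $x,y\in F^\flat$ are joined by $(1-t)x+ty\in\calO_1^\flat$.
\end{proof}

Our first application is a presentation of $J(F)$.
For distinct $x,y\in F^\flat$ consider the elements
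\begin{gather}
\label{five}
\{x\}-\{y\}+\Bigl\{\frac yx\Bigr\}-\Bigl\{\frac{y(1-x)}{x(1-y)}\Bigr\}+\Bigl\{\frac{1-x}{1-y}\Bigr\},\\
\label{two}
\{x\}+\{1/x\},\qquad\{x\}+\{1-x\}.
\end{gather}
Let $\wedge^2F^\times$ be the quotient of $F^\times\otimes_\dbZ F^\times$ by the elements $a\otimes b+b\otimes a$, and define $\lambda\colon\dbZ[F^\flat]\to\wedge^2F^\times$ by $\lambda\{x\}=x\wedge(1-x)$.
The cokernel of $\lambda$ is $K_2(F)$.
Direct expansion shows that $\lambda$ kills \eqref{five} and $\{x\}+\{1-x\}$, and maps $\{x\}+\{1/x\}$ to $x\wedge(-x)$.
In particular, the elements \eqref{five} and \eqref{two} lie in $N^2(F)$.
All this applies to $K$ as well.

The Bloch group $B(F)$ is the quotient of $\Ker(\lambda)$ by the elements \eqref{five}.
Suslin proved that $B(F)\to B(F(t))$ is an isomorphism for every infinite field $F$ \cite[Cor.\ 5.6]{Sus91}.

\begin{prop}
\label{presentation}
The kernel of $\Lam[F^\flat]\to J(F)$, $\{x\}\mapsto[x]$, is generated by the elements \eqref{five} and \eqref{two}.
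\end{prop}
\begin{proof}
Let $\calB(F)$ be the quotient of $\Lam[F^\flat]$ by these elements, and define $\calB(K)$ similarly.

We first show that the image of $N^2(K)$ in $\calB(K)$ comes from $\calB(F)$.
Let $\alpha\in\dbZ[K^\flat]$ have trivial image in $E^2(K)$.
After changing $\alpha$ by elements $\{x\}+\{1/x\}$, we have $\lambda(\alpha)=q\omega$ for some $\omega\in\wedge^2K^\times$.
The tame symbols of $\omega$ are killed by $q$, so they are powers of $\zeta$.
We may change $\omega$ by multiples of the elements $\zeta\wedge P$, with $P$ monic irreducible, as these are killed by $q$.
So we may assume that its tame symbol at every $P$ is trivial.
By Milnor's exact sequence \cite[Th.\ 2.3]{Mil70}, $\omega=\omega_0+\lambda(\beta)$ with $\omega_0\in\wedge^2F^\times$ and $\beta\in\dbZ[K^\flat]$.
Then $\lambda(\alpha-q\beta)=q\omega_0$.
Since $K_2(F)\to K_2(K)$ is injective, $q\omega_0=\lambda(\alpha_0)$ with $\alpha_0\in\dbZ[F^\flat]$.
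Thus $\alpha-q\beta-\alpha_0$ defines an element of $B(K)$, and the assertion follows from Suslin's theorem.

Next, for $c\in F$ there is a specialization map $\calB(K)\to\calB(F)$.
It sends $\{x\}$ to $\{x(c)\}$, where $\{0\},\{1\},\{\infty\}$ are read as zero.
This clearly respects \eqref{two}.
The element \eqref{five} is the alternating sum of the cross-ratios of five points of the projective line, and modulo \eqref{two} it is alternating in these points.
If all five cross-ratios degenerate at $c$, there is nothing to check.
Otherwise we may change the coordinate so that four of the points have distinct values at $c$.
If the fifth value differs from these, we obtain an element \eqref{five} over $F$.
If it equals one of them, then three terms degenerate and the other two cancel.

Now let $\alpha\in N^2(F)$.
The coefficients of \eqref{five} add up to $1$, so we may assume that those of $\alpha$ add up to zero.
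Take $\tilde\alpha$ as in Proposition \ref{deformation}.
Its class in $\calB(K)$ comes from $\calB(F)$, so its specializations at $0$ and $1$ agree.
Hence $\alpha$ is zero in $\calB(F)$.
\end{proof}

\section{Rational function fields}
\label{section function fields}
Let $Z(F)$ be the kernel in Theorem E, and let $M(F)\subseteq Z(F)$ be the span of the elements $[x]\otimes(-x)$.
Until the proof of Theorem E, we keep the assumption that $F$ is infinite and perfect, and put $K=F(t)$.
Our aim is:

\begin{prop}
\label{homotopy}
$Z(K)=Z(F)+M(K)$.
\end{prop}

Well-order the monic irreducible polynomials in $F[t]$ so that the degree is non-decreasing.
Fix such a polynomial $P$.
Let $d=\deg P$, $L=F[t]/(P)$, and
\[
m=\lfloor d/2\rfloor,\qquad m'=\lfloor(d-1)/2\rfloor.
\]
Thus $m'\leq m<d$ and $m+m'=d-1$.
Counting dimensions over $F$, we see that every $z\in L$ is the residue of a fraction
\begin{equation}
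\label{small}
\ell(z)=f_0/g_0,\qquad\deg f_0\leq m,\quad\deg g_0\leq m',\quad g_0\neq0.
\end{equation}
In particular, $L^\times$ is generated by residues of polynomials of degree $\leq m$.

Let $\calU\leq K^\times$ be generated by $F^\times$ and the monic irreducible polynomials $Q<P$.
It contains every nonzero polynomial of degree $<d$.
Let $\calW$ be the kernel of the residue map $\calU\to L^\times$.
Let $U$ and $W$ be the images of $\calU$ and $\calW$ in $V(K)$, and let $U'=U\oplus\Lam\cdot(P)$.
Then $U=\calU/\calU^q$ and $U/W=V(L)$ are free.
Put $J(U)=J(K)\cap E^2(U)$, and define $J(U')$ in the same way.

Call $w\in\calU$ \textbf{special} if $w=1$ or $w-1\in P\,\calU$.
Special elements lie in $\calW$, and their inverses are special.
A nonzero multiple of $P$ of degree $<2d$ lies in $P\,\calU$.
Hence:
\begin{equation}
\label{criterion}
\parbox{0.8\textwidth}{if $f,g\in\calU$ are polynomials of degree $<2d$ and $f\equiv g\pmod P$, then $f/g$ is special.}
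\end{equation}

For $a\in L^\times$ let $\tilde a\in F[t]$ be its representative of degree $<d$.
Write $e_a$ for the basis elements of the group ring $\dbZ[L^\times]$, and $I$ for its augmentation ideal.
Define a group homomorphism $\nu\colon\dbZ[L^\times]\to\calU$ by $\nu(e_a)=\tilde a$.
By \eqref{criterion}, the elements
\begin{equation}
\label{generators}
\nu\bigl((e_a-e_{a'})(e_b-e_{b'})\bigr)=\frac{\widetilde{ab}\cdot\widetilde{a'b'}}{\widetilde{ab'}\cdot\widetilde{a'b}}
\qquad\text{and}\qquad
w_f=\frac{f-P}f
\end{equation}
are special, where $f\in\calU$ is any monic polynomial of degree $d$.

The group $\nu(I)$ is generated by the nonzero polynomials of degree $<d$, and the kernel of $I\to L^\times$ is $I^2$.
Therefore $\calW$ is generated by $\nu(I^2)$ and the elements $w_Q$, with $Q<P$ irreducible of degree $d$.
The ideal $I$ is generated by the $e_b-1$ with $\deg\tilde b\leq m$.
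So $\calW$ is generated by the special elements
\begin{equation}
\label{short generators}
\tilde a\tilde b/\widetilde{ab}\quad(\deg\tilde b\leq m),\qquad w_Q\quad(Q<P,\ \deg Q=d).
\end{equation}

Let $D\subseteq J(U')$ be the span of the elements $[w]$ with $w\neq1$ special.
By \eqref{adjoin}, each $\eta\in E^2(U')$ is uniquely of the form $\eta_0+r(\eta)(P)$, with $\eta_0\in E^2(U)$ and $r(\eta)\in U$.
For $w\neq1$ special we have $r([w])=(w)$.

\begin{lem}
\label{exact}
The sequence $0\to J(U)\to J(U')\xrightarrow{r}W\to0$ is exact, and $J(U')=J(U)+D$.
\end{lem}
\begin{proof}
Up to sign, the image of $r(\eta)$ in $V(L)$ is the tame symbol of $\eta$ at $P$.
So $r(J(U'))\subseteq W$.
As the special elements generate $\calW$, we have $r(D)=W$.
\end{proof}

\begin{lem}
\label{residue}
If $\eta\in J(U)$ has trivial image in $E^2(L)$, then $\eta\in D$.
\end{lem}
\begin{proof}
Call $x\in K$ \textbf{short} if $x,1-x\in\calU$ and $x=f/g$ for polynomials $f,g\in\calU$ with $\deg f\leq d+m$ and $\deg g\leq d$.
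Since $K_2(F)/q\to K_2(K)/q$ is injective, $J(K)\cap E^2(F)=J(F)$.
Apply Lemma \ref{exact} to the polynomials preceding $P$.
By induction, $J(U)$ is spanned by $J(F)$ and the elements $[w]$, where $w\neq1$ is one of the generators \eqref{short generators} attached to such a polynomial.
These $w$ are short.
So $J(U)$ is spanned by the $[x]$ with $x$ short.

Let $x=f/g$ be short, with residue $z\in L^\flat$, and let $y=\ell(z)=f_0/g_0$ be as in \eqref{small}.
Then $y$ is short too.
We claim that
\begin{equation}
\label{lift}
[x]\equiv[y]\pmod D.
\end{equation}
We may assume that $x\neq y$.
The polynomials $fg_0$ and $gf_0$ have degree $<2d$ and are congruent modulo $P$, so $x-y\in P\,\calU$.
If $w$ is one of the last three arguments in \eqref{five}, then $w\in\calU$, and $1-w$ is, respectively,
\begin{equation}
\label{differences}
\frac{x-y}x,\qquad\frac{x-y}{x(1-y)},\qquad\frac{x-y}{1-y}.
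\end{equation}
So these three arguments are special, and \eqref{lift} follows from the five-term relation.

Define $\varphi\colon\Lam[L^\flat]\to J(U')/D$ by $\varphi\{z\}=[\ell(z)]$.
Take distinct $z,z'\in L^\flat$, and now put $x=\ell(z)$ and $y=\ell(z')$.
The numerator of $x-y$ has degree at most $m+m'<d$, so $x-y\in\calU$.
The last three arguments in \eqref{five} are quotients of polynomials in $\calU$ of degree at most $2m\leq d$.
By \eqref{differences}, all five arguments are short.
So are $1/x$ and $1-x$.
By \eqref{lift}, $\varphi$ therefore kills the elements \eqref{five} and \eqref{two} for $L$.

The field $L$ is infinite and perfect, so by Proposition \ref{presentation}, $\varphi$ factors through $J(L)$.
By \eqref{lift} again, the composite $J(U)\to J(L)\to J(U')/D$ is the natural map, since this holds for every $[x]$ with $x$ short.
The lemma follows.
\end{proof}

\begin{lem}
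\label{quadratic}
The kernel of $W\otimes U\to E^2(U)$ is spanned by the tensors $(w)\otimes(-w)$ with $w$ special.
\end{lem}
\begin{proof}
Let $Y$ be the quotient of $W\otimes U$ by these tensors.
For $w,w'\in\calW$ define elements of $Y$ by
\[
\kappa(w)=(w)\otimes(-w),\qquad\beta(w,w')=(w)\otimes(w')+(w')\otimes(w).
\]
By Lemma \ref{linear algebra}(a) we have to show that $\kappa=0$.
Now $\kappa(ww')=\kappa(w)+\kappa(w')+\beta(w,w')$, and the special elements generate $\calW$.
So it suffices to prove that the symmetric bilinear map $\beta$ vanishes.
The same identity shows that
\begin{equation}
\label{orthogonal}
\beta(w,w')=0\quad\text{if $w$, $w'$ and $w/w'$ are special.}
\end{equation}
For monic $f,f'\in\calU$ of degree $d$ we have $w_f-w_{f'}=P(f-f')/ff'$ and $\deg(f-f')<d$.
Hence $w_f/w_{f'}$ is special, and
\begin{equation}
\label{monic}
\beta(w_f,w_{f'})=0.
\end{equation}

Next we show that $\beta$ vanishes on $\nu(I^2)\times\nu(I^2)$.
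For $x_1,\ldots,x_4\in I$ put
\[
\Phi(x_1,x_2,x_3,x_4)=\beta(\nu(x_1x_2),\nu(x_3x_4)).
\]
This is additive in each variable, and symmetric in $x_1,x_2$ and in $x_3,x_4$.
By \eqref{generators} and \eqref{orthogonal},
\[
\Phi(e_a-e_{a'},\ e_b-1,\ e_a-e_{a'},\ e_c-1)=0.
\]
So for fixed $x_2,x_4\in I$ we have $\Phi(x,x_2,x,x_4)=0$ when $x$ is $e_a-1$, $e_{a'}-1$, or their difference.
It follows that $\Phi$ is skew-symmetric in $x_1,x_3$.
Consequently, each permutation of the variables multiplies $\Phi$ by a sign.
A factor from $\dbZ[L^\times]$ can be moved between $x_1$ and $x_2$, and hence between any two variables.
(These symmetries also give $2\Phi=0$, so the next two paragraphs matter only for $p=2$.)

Let $A_0\leq L^\times$ be generated by the $a$ with $\deg\tilde a\leq m'$.
Let $I_0$ be the ideal generated by the corresponding elements $e_a-1$; it is the kernel of $\dbZ[L^\times]\to\dbZ[L^\times/A_0]$.
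If $\deg\tilde a\leq m'$ and $\deg\tilde b\leq m$, then $\widetilde{ab}=\tilde a\tilde b$, that is, $\nu((e_a-1)(e_b-1))=1$.
So for $u,v\in\dbZ[L^\times]$,
\[
\Phi(u(e_a-1),v(e_b-1),x_3,x_4)=\Phi(e_a-1,e_b-1,uvx_3,x_4)=0.
\]
Thus $\Phi$ vanishes as soon as one variable lies in $I_0$.

If $d$ is odd, then $m=m'$, so $I_0=I$ and $\Phi=0$.
Let $d=2m$ be even.
By \eqref{small}, every nontrivial coset of $A_0$ contains an element $a$ such that $\tilde a$ is monic of degree $m$.
The corresponding elements $e_a-1$ therefore span the group $I/I_0$.
For two such elements $a,b$, the polynomial $f=\tilde a\tilde b$ is monic of degree $d$ and $\widetilde{ab}=f-P$.
Hence $\nu((e_a-1)(e_b-1))=w_f$.
By \eqref{monic}, $\Phi=0$ in this case too.

In view of \eqref{monic}, it remains to show that $\beta(w_Q,w_2)=0$ for $Q<P$ of degree $d$ and $w_2=\nu((e_b-1)(e_c-1))$.
Let $a$ be the residue of $Q$, so that $\tilde a=Q-P$, and put
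\[
w_1=w_Q\cdot\nu((e_a-1)(e_b-1))=\frac{\widetilde{ab}}{Q\,\tilde b}.
\qquad\text{Then}\qquad
\frac{w_1}{w_2}=\frac{\widetilde{ab}\cdot\tilde c}{Q\cdot\widetilde{bc}}.
\]
By \eqref{criterion}, $w_1$, $w_2$ and $w_1/w_2$ are special, so $\beta(w_1,w_2)=0$.
Since $\Phi=0$, this gives $\beta(w_Q,w_2)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{homotopy}]
An element of $Z(K)$ involves only finitely many irreducible polynomials, and it lies in $Z(F)$ if it involves none.
We use induction on the largest of them, say $P$.
It suffices to show that every $\xi\in Z(K)\cap(J(U')\otimes U')$ is congruent modulo $M(K)$ to an element of $J(U)\otimes U$.

Let $w\neq1$ be special, and write $w-1=Pu$ with $u\in\calU$.
Then
\[
[w]\otimes(P)+[w]\otimes(u)=-[1-w]\otimes(w-1)\in M(K).
\]
Therefore
\begin{equation}
\label{DP}
D\otimes(P)\subseteq M(K)+J(U')\otimes U.
\end{equation}
By Lemma \ref{exact} we may thus assume that $\xi=\eta\otimes(P)+\xi_1$, with $\eta\in J(U)$ and $\xi_1\in J(U')\otimes U$.

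Write $(r\otimes1)(\xi_1)=\sum w_i\otimes u_i\in W\otimes U$.
The image of $\xi$ in $E^3(U')$ is zero, and its coefficient of $(P)$ in \eqref{adjoin} is $\eta-\sum w_iu_i$.
So $\eta=\sum w_iu_i$ has trivial image in $E^2(L)$.
By Lemma \ref{residue} and \eqref{DP}, we may change $\xi$ once more and assume that $\eta=0$.

The same computation now shows that $(r\otimes1)(\xi)$ lies in the kernel of $W\otimes U\to E^2(U)$.
For $w\neq1$ special, $[w]\otimes(-w)$ lies in $M(K)\cap(J(U')\otimes U)$, and $r\otimes1$ maps it to $(w)\otimes(-w)$.
By Lemma \ref{quadratic} we may therefore assume that $(r\otimes1)(\xi)=0$.
As $U$ is free, Lemma \ref{exact} gives $\xi\in J(U)\otimes U$.
\end{proof}

\begin{proof}[Proof of Theorem E]
Suppose first that $F$ is finite.
Then $V(F)=\Lam v$, and $(-1)=kv$ with $k=0$ or $k=q/2$.
We have $(1+k)v^2=0$ in $E^2(F)$.
So either $E^2(F)=0$, or $q=2$, $k=1$ and $E^*(F)=\dbF_2[v]$.
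In both cases $Z(F)=0$.

Next suppose that $F$ has characteristic $l>0$, so that $l\neq p$.
Passing to the perfect closure does not change $V(F)$ or $E^*(F)$.
Nor does it change $J(F)$ or $M(F)$, because $[x^l]=l^2[x]$ and $(-x^l)=l\cdot(-x)$.
Thus we may assume that $F$ is infinite and perfect.

For $c\in F$ let $\spe_c\colon K^\times\to F^\times$ send a function to the leading coefficient of its expansion in $t-c$.
This induces a map $\spe_c\colon E^2(K)\otimes V(K)\to E^2(F)\otimes V(F)$, which is the identity on constants.
Let $x\in K^\flat$.
If $x(c)$ is $0$, $1$ or $\infty$, then, respectively, $\spe_c(1-x)=1$, $\spe_c(x)=1$ or $\spe_c(1-x)=-\spe_c(x)$.
In these cases $[x]$ specializes to zero.
Otherwise $[x]\otimes(-x)$ specializes to $[x(c)]\otimes(-x(c))$.
Hence $\spe_c(M(K))\subseteq M(F)$.

Now let $\xi\in Z(F)$.
It is the image of an element of $N^3(F)$.
Proposition \ref{deformation} gives $\tilde\xi\in Z(K)$ with $\xi=\spe_1(\tilde\xi)-\spe_0(\tilde\xi)$.
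By Proposition \ref{homotopy}, $\tilde\xi=\xi_0+\mu$ with $\xi_0\in Z(F)$ and $\mu\in M(K)$.
Therefore $\xi=\spe_1(\mu)-\spe_0(\mu)\in M(F)$.
\end{proof}

\end{document}
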